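\documentclass[a4paper,oneside,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=false,pdfborder={0 0 0}}
\setlist[itemize]{itemsep=1pt, topsep=4pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\Loop}{\mathsf{Loop}}
\newcommand{\Var}{\operatorname{Var}}
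\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}

\title{A phase of large loops in the loop~$O(n)$ model\\ for every~$0<n\le 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the loop~$O(n)$ model on the square lattice has a phase transition for every~$n\in(0,1]$. When the edge-weight is large, the model has a unique translation-invariant Gibbs measure, under which the expected diameter of the loops is infinite. Moreover, a finite box contains arcs of polynomial size, whatever the boundary conditions. The same conclusions hold on the hexagonal lattice in an explicit region of parameters that reaches down to~$n=4/5$.

For~$n<1$ the model is not positively associated, and no Ising model can be extracted from it by colouring the loops. We rely instead on a concavity property of the weight~$n^{\#\text{loops}}$. This property is exact for the random-cluster model with~$q\le1$ and fails for the loop model, but planarity confines the failure to a sparse set of interactions.
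\end{abstract}

\section{Introduction}\label{sec:intro}

The loop~$O(n)$ model~\cite{DMNS81} is a random family of non-crossing loops on a planar lattice, with a weight~$n$ per loop and a weight~$x$ per edge. For every~$n\in(0,2]$ it is predicted to have a phase of small loops for small~$x$, and a \emph{dense} phase of large loops for large~$x$. This prediction is due to Nienhuis~\cite{Nie82} on the hexagonal lattice~$\bbH$, where the transition should occur at~$x_c(n)=(2+\sqrt{2-n})^{-1/2}$, and to Bl\"ote and Nienhuis~\cite{BN89} on the square lattice~$\bbZ^2$. The present paper concerns the second phase when~$n\le1$.

A \emph{loop configuration}~$\omega$ on~$\bbH$ or~$\bbZ^2$ is a subgraph with even degrees, together with a choice of one of the two non-crossing pairings of the edges at each vertex of degree four. Once its corners are rounded,~$\omega$ is a family of disjoint simple curves, which we call \emph{strands}. A strand is either a loop or a bi-infinite path.

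Each vertex~$v$ has a weight~$\mathrm{wt}_v(\omega)$, equal to~$1$ if~$v$ is not visited. On~$\bbH$, a visited vertex has weight~$x>0$. On~$\bbZ^2$ there are three parameters~$\su,\sv,\sw>0$. A vertex visited once has weight~$\su$ if the strand turns there and~$\sv$ if it goes straight, and a vertex visited twice has weight~$\sw$. The model with \emph{edge-weight}~$x$ is the case~$(\su,\sv,\sw)=(x,x,x^2)$.

A \emph{domain}~$\calD$ is the set of faces enclosed by a simple cycle, and~$V_\calD$ is the set of vertices of these faces. For a loop configuration~$\xi$, set
\[
	\Loop_\calD^\xi(\omega)\;\propto\; n^{\ell(\omega)}\prod_{v\in V_\calD}\mathrm{wt}_v(\omega).
\]
Here~$\ell(\omega)$ counts the loops visiting~$V_\calD$, and~$\omega$ must agree with~$\xi$ on the edges not bordering~$\calD$ and on the pairings outside~$V_\calD$. A \emph{Gibbs measure} is a measure whose conditional laws in domains are of this form. On both lattices we index the faces by the translation group~$\bbZ^2$, and write~$\Lambda_L$ for the domain~$\{-L,\dots,L\}^2$.

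As in~\cite{GM18}, \emph{exponential decay} means that, under~$\Loop_\calD^\emptyset$, the length of the longest loop surrounding the face~$0$ has an exponential tail, uniformly in~$\calD$. We say that the model \emph{exhibits large loops} if the following two statements hold.
\begin{itemize}
\item[(i)] There exists~$c>0$ such that, for all large~$L$ and all~$\xi$,
\[
	\Loop_{\Lambda_L}^\xi\big[\text{some strand has an arc of diameter at least~$cL^{1/4}$ in~$\Lambda_L$}\big]\ge 1-e^{-L}.
\]
\item[(ii)] There is exactly one translation-invariant Gibbs measure. Almost surely under it, either every face is surrounded by infinitely many loops, or there is a bi-infinite path. In particular, the largest diameter of a strand bordering the face~$0$ has infinite expectation.
\end{itemize}
By a union bound over the faces of~$\Lambda_L$, statement~(i) excludes exponential decay. Our main result is the following.

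\begin{thm}\label{thm:square}
For every~$n\in(0,1]$ there exists~$M(n)$ such that the loop~$O(n)$ model on~$\bbZ^2$ exhibits large loops whenever~$\sw\ge M(n)\max\{1,\su,\sv\}$.
\end{thm}

With edge-weight~$x$, a given loop of length~$m$ is present with probability at most~$nx^m$, as one sees by deleting it. At most~$m3^m$ such loops surround a given face. The theorem therefore yields a phase transition.

\begin{cor}
For every~$n\in(0,1]$, the loop~$O(n)$ model on~$\bbZ^2$ with edge-weight~$x$ exhibits exponential decay for~$x<1/3$, and large loops for all sufficiently large~$x$.
\end{cor}

On the hexagonal lattice the method applies without a small parameter, but in a shorter range of~$n$.

\begin{thm}\label{thm:hex}
The loop~$O(n)$ model on~$\bbH$ exhibits large loops whenever
\begin{equation}\label{eq:region}
	\frac45\le n\le1\qquad\text{and}\qquad\Big|\frac1{nx^2}-1\Big|\le n-\frac45 .
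\end{equation}
\end{thm}

These results fall short of the full prediction. We do not locate the transition, we do not obtain Russo--Seymour--Welsh estimates, and we do not exclude the bi-infinite path in~(ii). See Section~\ref{sec:open}.

On~$\bbH$, macroscopic loops were previously found for~$n\in[1,2]$ at~$x_c(n)$ in~\cite{DGPS21}, near~$n=x=1$ in~\cite{CGHP20}, and for~$n=2$ in~\cite{GM21,GL23}. Glazman, Harel and Zelesko~\cite{GHZ25} proved that every face is surrounded by infinitely many loops for~$n\in[1,2]$ and~$x\in[1/\sqrt2,1]$. All these works need~$n\ge1$, either for an FKG inequality or for the splitting~$n=1+(n-1)$, which Glazman and Manolescu~\cite{GM18} used to prove exponential decay slightly beyond~$x=1/\sqrt3$. For all~$n>0$, exponential decay slightly beyond the critical point of the self-avoiding walk is due to Taggi~\cite{Tag18}.

The limit~$\sw=\infty$ on~$\bbZ^2$ is the loop representation of the self-dual random-cluster model with~$q=n^2$. For~$q<1$, non-coexistence of infinite clusters in the half-plane was proved in~\cite{KK26}, and convergence of the interface to SLE is the subject of the preprint~\cite{OAI26}. That limit is exactly solvable, whereas Theorem~\ref{thm:square} covers an open set of weights. For small~$n$, we know of no earlier open set of parameters with large loops on any planar lattice.

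The proof has three steps. Colour the regions between the strands~$+$ and~$-$; a phase of small loops is one in which the symmetry between the colours is broken. First, we show that this cannot happen if a Poincar\'e inequality holds for the model and for its small local perturbations. Second, we seek this inequality through a known criterion for birth-and-death dynamics~\cite{BCDP06,KKO13,CCCYZ25}. The random-cluster model with~$q\le1$ satisfies the criterion because an edge joins at most two clusters. In the loop model a local move may join three clusters or more, and an error term appears. The key observation is that two distant moves contribute to the error only if they touch the same three clusters. Since~$K_{3,3}$ is not planar, three mutually distant moves never do so. This is enough on~$\bbH$. Third, on~$\bbZ^2$ we represent each contour of vacant edges as a single rare move of this kind, added to a random-cluster model.

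\section{The Poincar\'e connection}\label{sec:bochner}

Consider a finite set of \emph{atoms}, a non-empty family~$\calS$ of sets of atoms which is closed under taking subsets, and a probability measure~$\bbP$ with support~$\calS$. Write~$S+a$ for~$S\cup\{a\}$ and~$S-a$ for~$S\setminus\{a\}$. An atom~$a\notin S$ is \emph{addable} to~$S$ if~$S+a\in\calS$. Unless stated otherwise, sums run over addable atoms. For addable~$a$ and~$b$, set
\[
	r_a=\frac{\bbP(S+a)}{\bbP(S)},\qquad
	\rho_{ab}=\frac{\bbP(S+a+b)\,\bbP(S)}{\bbP(S+a)\,\bbP(S+b)}\,\ind_{\{a\ne b\}},\qquad
	\nabla_aF=F(S+a)-F(S).
\]
All three quantities depend on~$S$.

The following criterion is that of Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ25}. The proof is the Bochner argument of~\cite{BCDP06,KKO13}, adapted to this setting in~\cite{GJMPPS26}. We include it as it is short.

\begin{prop}\label{prop:bochner}
Let~$\delta>0$. Suppose that, for all~$S\in\calS$ and all real vectors~$(g_a)$,
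\begin{equation}\label{eq:criterion}
	\sum_{a,b}(\rho_{ab}-1)\,g_ag_b\le(1-\delta)\sum_a g_a^2/r_a .
\end{equation}
Then~$\Var(F)\le\delta^{-1}\,\bbE\sum_ar_a(\nabla_aF)^2$ for every~$F:\calS\to\mathbb R$.
\end{prop}

\begin{proof}
Set~$\mathcal LF=B-D$, where~$B=\sum_ar_a\nabla_aF$ and~$D=\sum_{a\in S}\nabla_aF(S-a)$. Then~$\mathcal L$ generates an irreducible reversible Markov chain, with Dirichlet form~$\mathcal E(F)=\bbE\sum_ar_a(\nabla_aF)^2$. Write~$\varphi_a=\nabla_aF$ and~$\psi_{ab}=\nabla_a\nabla_bF$. The identity~$\bbE\sum_{a\in S}G(a,S-a)=\bbE\sum_ar_aG(a,S)$ gives
\begin{align*}
	\bbE[BD]&=\bbE\sum_{a,b}r_ar_b\rho_{ab}\,(\varphi_a+\psi_{ab})\varphi_b,\\
	\bbE[D^2]&=\mathcal E(F)+\bbE\sum_{a,b}r_ar_b\rho_{ab}\,(\varphi_a+\psi_{ab})(\varphi_b+\psi_{ab}).
\end{align*}
As~$\rho$ and~$\psi$ are symmetric,
\[
	\bbE[(\mathcal LF)^2]=\mathcal E(F)+\bbE\sum_{a,b}r_ar_b\big[(1-\rho_{ab})\varphi_a\varphi_b+\rho_{ab}\psi_{ab}^2\big]\ge\delta\,\mathcal E(F),
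\]
by~\eqref{eq:criterion} with~$g_a=r_a\varphi_a$. Hence every non-zero eigenvalue of~$-\mathcal L$ is at least~$\delta$.
\end{proof}

From now on~$q=n^2\le1$. We will always check~\eqref{eq:criterion} in the same way. To each addable atom~$a$ we attach a finite set~$\calP_a$, namely the set of pairs of clusters that~$a$ merges, and we define
\[
	R(a,b)=\rho_{ab}-1+(1-q)\,|\calP_a\cap\calP_b| .
\]
Since~$\sum_{a,b}|\calP_a\cap\calP_b|\,g_ag_b=\sum_P\big(\sum_{a:\,P\in\calP_a}g_a\big)^2\ge0$, we have
\begin{equation}\label{eq:R}
	\sum_{a,b}(\rho_{ab}-1)\,g_ag_b\le\sum_{a,b}R(a,b)\,g_ag_b .
\end{equation}
This is where the sign of~$1-q$ matters. For the random-cluster model, with edges as atoms,~$R$ is diagonal and non-positive. This is the log-concavity behind the results of~\cite{ALOV19,BH20,CCCYZ25} for~$q\le1$. For the loop model,~$R$ is the error term to be controlled.

\section{No room for two phases}\label{sec:phases}

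A \emph{coloured configuration}~$\sigma$ is a loop configuration with a colouring of the complementary regions by~$\pm1$, such that the colour changes across every strand. These regions are the \emph{clusters}, and each face takes the colour of the cluster containing its centre. Every loop configuration has two colourings. For a coloured configuration~$\xi$, let~$\bbP_L^\xi$ be the measure~$\Loop^\xi_{\Lambda_L}$, with the colouring that agrees with~$\xi$ outside~$\Lambda_L$.

Distances on~$\bbZ^2$ are taken in the supremum norm, and~$\tau_z$ is the translation bringing~$z$ to the origin. An \emph{observable of range}~$k\ge1$ is a function~$f$ of~$\sigma$, with~$|f|\le1$, that depends only on the colours and pairings within distance~$k$ of the origin. Constants~$c,C>0$ may change from line to line. In this section they depend only on the parameters of the model.

An \emph{encoding} of the model consists of a coloured configuration~$\sigma^\circ$ and, for each large~$L$, of:
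\begin{itemize}
\item a subset~$\calX_L$ of the support of~$\bbP_L^{\sigma^\circ}$, containing every element of this support whose colours agree with~$\sigma^\circ$ outside~$\Lambda_{L-5}$;
\item a family~$\calS$ as in Section~\ref{sec:bochner} and a bijection~$\Psi:\calS\to\calX_L$, through which we view~$\bbP:=\bbP^{\sigma^\circ}_L(\,\cdot\,|\,\calX_L)$ as a measure on~$\calS$;
\item a \emph{size}~$|a|\ge1$ for every atom, and a \emph{position}~$T_S(a)$, made of~$|a|$ points of~$\{-2L,\dots,2L\}^2$, for every~$S\in\calS$ and every addable~$a$.
\end{itemize}
The encoding is \emph{good} if there exist~$\delta,\eta\in(0,1]$ and~$C$ such that the following hold for all~$L$ and~$S$.
\begin{itemize}
\item[(H1)] We have~$\rho_{ab}\le C$, and~$\sum_{a,b}(\rho_{ab}-1)g_ag_b\le(1-\delta)\sum_ae^{-\eta|a|}g_a^2/r_a$ for all~$(g_a)$.
\item[(H2)] With~$h_a:=|a|\,e^{2\eta|a|}\sqrt{r_a}$, we have~$\sum_{a:\,z\in T_S(a)}|a|\,h_a\le C$ for all~$z$.
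\item[(H3)] For every observable~$f$ of range~$k$, the function
\begin{equation}\label{eq:F}
	F(\sigma)=\sum_{z\in\bbZ^2}\big(f(\tau_z\sigma)-f(\tau_z\sigma^\circ)\big)
\end{equation}
satisfies~$|\nabla_aF|\le Ck^2|a|$. Moreover,~$\nabla_a\nabla_bF=0$ whenever it is defined and the positions of~$a$ and~$b$ are more than~$Ck$ apart.
\end{itemize}

\begin{prop}\label{prop:main}
A loop~$O(n)$ model that has a good encoding exhibits large loops.
\end{prop}

The proposition follows from a concentration bound which is uniform in the boundary conditions. Write~$A_Lf=|\Lambda_L|^{-1}\sum_{z\in\Lambda_L}f\circ\tau_z$.

\begin{lem}\label{lem:conc}
Suppose that the model has a good encoding. For every observable~$f$ of range~$k\le L$ there is a number~$m_L(f)$ such that, for all~$\xi$ and all~$\theta\in(0,1]$,
\begin{equation}\label{eq:conc}
	\bbP_L^\xi\Big[\,|A_Lf-m_L(f)|>\theta+\frac{Ck}L\,\Big]\le\exp\Big(CL-\frac{c\,\theta^2L^2}{k^4}\Big).
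\end{equation}
\end{lem}

\begin{proof}
Let~$F$ be given by~\eqref{eq:F}, and let~$\bbP^s\propto e^{sF}\bbP$. Its ratios are~$r^s_a=r_ae^{s\nabla_aF}$ and~$\rho^s_{ab}=\rho_{ab}e^{s\nabla_a\nabla_bF}$. Set~$t=Ck^2|s|$, with the constant of~(H3), and suppose that~$t\le\eta$. Then~$|s\nabla_a\nabla_bF|\le2t\min\{|a|,|b|\}$, so that
\[
	r_a^s\le e^{\eta|a|}r_a\qquad\text{and}\qquad|\rho^s_{ab}-\rho_{ab}|\le Ct\,|a||b|\,e^{\eta(|a|+|b|)}\,\ind_{\{a\approx b\}},
\]
where~$a\approx b$ means that the positions are within distance~$Ck$. Given~$(g_a)$, set~$\tilde g_a=e^{-\eta|a|/2}g_a/\sqrt{r_a}$. By~(H2),~$h_a\sum_{b\approx a}h_b\le Ck^2|a|h_a\le Ck^2$. Hence
\[
	\sum_{a,b}|\rho^s_{ab}-\rho_{ab}|\,|g_ag_b|\le Ct\sum_{a\approx b}h_ah_b\,|\tilde g_a\tilde g_b|\le Ctk^2\sum_a\tilde g_a^2 .
\]
If~$|s|\le ck^{-4}$, the last expression is at most~$\frac\delta2\sum_a\tilde g_a^2$. By~(H1),~$\bbP^s$ then satisfies~\eqref{eq:criterion} with~$\delta/2$ in place of~$\delta$. Proposition~\ref{prop:bochner},~(H3) and~(H2) give
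\[
	\frac{d^2}{ds^2}\log\bbE[e^{sF}]=\Var_{\bbP^s}(F)\le Ck^4\max_S\sum_ah_a^2\le Ck^4L^2\qquad\text{for }|s|\le ck^{-4}.
\]
Markov's inequality with~$s=\pm c\theta k^{-4}$ now yields
\begin{equation}\label{eq:conc0}
	\bbP\big[\,|F-\bbE F|>\theta|\Lambda_L|\,\big]\le2\exp(-c\theta^2L^2/k^4).
\end{equation}

It remains to change the boundary conditions. The \emph{core} of a configuration consists of the colours in~$\Lambda_{L-5}$ and the pairings at the interior vertices of~$\Lambda_{L-5}$. Under each of~$\bbP$ and~$\bbP_L^\xi$, every core has between~$1$ and~$e^{CL}$ extensions. Only~$O(L)$ loops visit a vertex of~$V_{\Lambda_L}$ outside the core. Thus the weight of any extension is within a factor~$e^{CL}$ of the weight of the vertices and loops of the core. It follows that~$\bbP_L^\xi(E)\le e^{CL}\,\bbP(E)$ for every event~$E$ determined by the core.

Finally, let~$A'$ be the part of the sum~$A_Lf$ made of the terms determined by the core. Then~$|A_Lf-A'|\le Ck/L$, and on~$\calX_L$ the variable~$F/|\Lambda_L|-A'$ is within~$Ck/L$ of a constant. So~\eqref{eq:conc} follows from~\eqref{eq:conc0}.
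\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We start with~(i). Let~$k=c_1L^{1/4}$, and let~$f$ be the colour of the face~$0$ multiplied by~$(-1)^N$, where~$N$ counts the loops of diameter less than~$k$ around this face. This observable has range at most~$Ck$. If~$c_1$ is small and~$L$ is large, Lemma~\ref{lem:conc} shows that
\[
	\bbP_L^\xi\big[\,|A_Lf-m_L(f)|\le\tfrac14\,\big]\ge1-e^{-L}\qquad\text{for all }\xi .
\]
Exchanging the colours of~$\xi$ turns the law of~$A_Lf$ into that of~$-A_Lf$, so~$|m_L(f)|\le1/4$. Hence~$|A_Lf|\le1/2$ with probability at least~$1-e^{-L}$.

On the other hand, suppose that~$\Lambda_L$ contains no arc of diameter at least~$k$. Then every strand meeting~$\Lambda_{L-Ck}$ is a loop of diameter less than~$k$. Crossing such a loop changes both the colour and the parity of~$N$, so~$f\circ\tau_z$ is constant for~$z\in\Lambda_{L-Ck}$. This forces~$|A_Lf|>1/2$, and~(i) follows.

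We turn to~(ii). Existence is standard. Any subsequential limit of spatial averages of the measures~$\bbP_L^\xi$ is translation-invariant and has finite energy. By~\cite{BK89} it has at most one infinite cluster of each colour, and hence at most one bi-infinite path. The kernels~$\xi\mapsto\Loop_\calD^\xi$ are continuous at such configurations, so the limit is a Gibbs measure (compare~\cite[Sec.~4.4]{Gri06}).

Take now any translation-invariant Gibbs measure, and choose one of the two colourings with a fair coin. The resulting measure~$\nu$ is invariant under translations and under the exchange of colours, and its conditional laws in~$\Lambda_L$ are the~$\bbP_L^\xi$. By Lemma~\ref{lem:conc},~$A_Lf-m_L(f)\to0$ in~$\nu$-probability for every observable~$f$. Therefore~$\nu(f)=\lim_Lm_L(f)$, which proves uniqueness, and~$\nu$ is ergodic.

By ergodicity and symmetry, either there is almost surely no infinite cluster, or there are almost surely infinite clusters of both colours. In the first case every face is surrounded by infinitely many loops. In the second, a path of faces joining two infinite clusters of opposite colours crosses the strands an odd number of times, and crosses each loop an even number of times. It therefore crosses a bi-infinite path.

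Finally, a loop surrounding the face~$0$ borders a face~$(j,0)$ with~$j\ge0$, and then has diameter at least~$cj$. If the expectation in~(ii) were finite, there would be no bi-infinite path and, by the Borel--Cantelli lemma, only finitely many such loops.
\end{proof}

\section{\texorpdfstring{$q=n^2$}{q = n2}: the hexagonal lattice}\label{sec:hex}

Let~$\sigma^\circ$ be the empty configuration coloured~$-$, and let~$\calX_L$ be the whole support of~$\bbP_L^{\sigma^\circ}$. The atoms are the faces of~$\Lambda_L$. Each has size~$1$ and is its own position. The configuration~$\Psi(S)$ has colour~$+$ exactly on~$S$.

View~$S$ as a set of vertices of the triangular lattice dual to~$\bbH$. Let~$\kappa(S)$,~$E(S)$ and~$\Delta(S)$ be the numbers of connected components, edges and triangles of the subgraph it induces. The number of loops is the number of components plus the number of holes, while~$|S|-E(S)+\Delta(S)$ is their difference. The number of edges of~$\Psi(S)$ is~$6|S|-2E(S)$. With~$y=x^{-2}$, we obtain
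\begin{equation}\label{eq:hexweight}
	\bbP(S)\propto y^{E(S)-3|S|}\;n^{-|S|+E(S)-\Delta(S)}\;q^{\kappa(S)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hex}]
The ratios~$r_a$ and~$\rho_{ab}$ take finitely many values, so~(H2) and the first part of~(H1) hold. Property~(H3) is clear. Let~$\calP_a$ be the set of pairs of distinct components of~$S$ adjacent to~$a$. We will show that
\begin{equation}\label{eq:dominant}
	\frac1{r_a}-R(a,a)>\sum_{b\ne a}|R(a,b)|\qquad\text{for all addable }a,
\end{equation}
with a margin that is uniform in~$L$,~$S$ and~$a$. By~\eqref{eq:R} and the inequality~$2|g_ag_b|\le g_a^2+g_b^2$, this gives~(H1) for small~$\delta$ and~$\eta$. Proposition~\ref{prop:main} then applies.

Set~$\lambda=y/n$,~$t=|\lambda-1|$ and~$p=1-n$. Condition~\eqref{eq:region} reads~$t+p\le1/5$, and it implies~$4/5\le y\le6/5$.

Suppose that~$j$ of the six neighbours of~$a$ lie in~$S$, that they form~$\alpha$ arcs around~$a$, and that they belong to~$m$ distinct components. By convention,~$\alpha=0$ if~$j\in\{0,6\}$. By~\eqref{eq:hexweight},
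\begin{equation}\label{eq:diag}
	\frac1{r_a}-R(a,a)=y^{3-j}\,n^{2m-\alpha-1}+1-(1-q)\binom m2 .
\end{equation}
For~$b\ne a$, let~$m'\le3$ be the number of components adjacent to both~$a$ and~$b$, so that~$|\calP_a\cap\calP_b|=\binom{m'}2$. Call~$b$ a \emph{twin} of~$a$ if~$m'=3$. \emph{A face has at most one twin}: with two twins, the three faces and the three components would form a~$K_{3,3}$ minor of the triangular lattice.

If~$b$ is not adjacent to~$a$, then~$\rho_{ab}=q^{\max\{m'-1,0\}}$. Thus~$R(a,b)=0$ unless~$b$ is a twin, in which case~$R(a,b)=(1-q)(2-q)$.

If~$b$ is adjacent to~$a$, let~$i\in\{0,1,2\}$ be the number of their common neighbours in~$S$. Then~$\rho_{ab}=\lambda n^{2m'-i}$, with~$2m'\ge i$. Hence~$R(a,b)$ is within~$t$ of the corresponding entry of the following table, whose empty cells cannot occur.
\[
\begin{array}{c|cccc}
	 & m'=0 & m'=1 & m'=2 & m'=3\\ \hline
	i=0 & 0 & n^2-1 & n^4-n^2 & \\
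	i=1 & & n-1 & n^3-n^2 & \\
	i=2 & & 0 & 0 & (1-q)(2-q)
\end{array}
\]
In particular~$|R(a,b)|\le t+(2-i)p$ for a neighbour which is not a twin. We now compare the two sides of~\eqref{eq:dominant}, using~\eqref{eq:diag}.
\begin{itemize}
\item If~$j=6$, the left side exceeds~$1$ and the right side is~$0$. If~$j=0$, the left side is~$1+y^3>3/2$ and the right side is at most~$6t\le6/5$.
\item If~$\alpha=1$, the left side is~$1+y^{3-j}\ge41/25$. The right side is at most~$5t+8p\le40/25$.
\item If~$\alpha=2$, then~$2\le j\le4$ and~$m\le2$, so the left side is at least~$\frac45n+n^2>1$. The right side is at most~$4t+4p\le4/5$.
\item If~$\alpha=3$ and~$m\le2$, the left side exceeds~$1$ and the right side is at most~$3t\le3/5$.
\item If~$\alpha=m=3$, the left side is~$4q-2$ and the right side is at most~$3t+(1-q)(2-q)$. Their difference is at least~$7n^2-n^4-4-3(n-\frac45)$. This function is increasing on~$[\frac45,1]$, and equals~$44/625$ at~$n=4/5$.
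\end{itemize}
This proves~\eqref{eq:dominant}.
\end{proof}

\section{All the way down: vacancies as hyperedges}\label{sec:square}

We now work on~$\bbZ^2$. The words \emph{adjacent} and \emph{connected} refer to nearest neighbours, while~\emph{$*$-connected} allows diagonal steps. Set~$\bfe=(1,0)$ and~$\eps=\max\{1,\su,\sv\}/\sw$, and assume that~$\eps\le1$.

The \emph{tile} at a vertex consists of the colours of the four faces around it, and of its pairing if it has one. A vertex is \emph{full} if it is visited twice, that is, if the four colours alternate. Otherwise it is a \emph{defect}. A full vertex is \emph{open} if its two~$+$ faces communicate through it, and \emph{closed} if its two~$-$ faces do. Its \emph{phase} is the parity, even or odd, of its~$+$ faces. Two full vertices at distance~$1$ share a face, so they have the same phase. Let~$\sigma^\circ$ be the configuration in which all vertices are full, closed and of even phase.

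We use the following standard fact (see~\cite{Tim13}). Let~$K$ be finite and connected, and let~$H$ be a~$*$-connected component of~$K^c$. Then the set~$\partial H\subset K$ of vertices at distance~$1$ from~$H$ is connected, and the set of vertices of~$H$ adjacent to~$K$ is~$*$-connected.

\paragraph{Contours.} In a configuration with finitely many defects, take the union of the~$3\times3$ squares of vertices centred at the defects. A \emph{contour}~$\gamma$ is a connected component~$K$ of this union, called its \emph{support}, together with the tiles on~$K$. Its size is~$|\gamma|=|K|$. The unbounded~$*$-connected component of~$K^c$ is its \emph{exterior}, and the others are its \emph{holes}.

For each of these components~$H$, the vertices of~$\partial H$ are full and share a phase, which we call the phase of~$H$. Let~$\sigma_\gamma$ be the configuration obtained by filling each~$H$ with closed tiles of its phase. The defects of~$\sigma_\gamma$ are at distance at least~$2$ from~$K^c$, and any~$*$-path along which the phase changes contains a defect. Hence \emph{components of different phases are at distance at least~$4$}.

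A contour is \emph{standard} if its exterior has even phase. For such a contour we move the odd holes, as in Dobrushin's argument for the hard-core gas~\cite{Dob68}. Set~$\hat H=H+\bfe$ for components of odd phase, and~$\hat H=H$ for the others. The \emph{footprint} of~$\gamma$ is
\[
	T(\gamma)=\bbZ^2\setminus\textstyle\bigcup_H\hat H .
\]
The sets~$\hat H$ are at mutual distance at least~$2$. They are therefore the~$*$-connected components of~$T(\gamma)^c$, and~$|T(\gamma)|=|\gamma|$. The footprint is connected, since any path between two of its vertices can be rerouted along the sets~$\partial\hat H$.

\paragraph{The encoding.} Let~$B$ be a finite set of vertices with connected complement. Define~$\calX(B)$ as the set of configurations that have the tiles of~$\sigma^\circ$ outside~$B$, and whose supports lie in~$B$ and are not adjacent to~$B^c$.

There are two kinds of atoms. A \emph{switch} is a vertex~$v\in B$, with size~$1$ and footprint~$\{v\}$. The other atoms are the standard contours whose footprints lie in~$B$ and are not adjacent to~$B^c$. Two atoms are \emph{compatible} if their footprints are disjoint and, when both are contours, non-adjacent. Let~$\calS(B)$ be the family of sets of pairwise compatible atoms. We take~$B=V_{\Lambda_L}$,~$\calX_L=\calX(B)$ and~$\calS=\calS(B)$.

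Fix~$S\in\calS$, and let~$a$ be an atom that belongs to~$S$ or is addable to it. For each contour~$\gamma\in S\setminus\{a\}$, the connected set~$T(a)$ lies in a single component~$\hat H$ of~$T(\gamma)^c$. Let~$d(a)$ be the number of such~$\gamma$ for which~$H$ has odd phase. The \emph{position} of an addable atom is~$T_S(a)=T(a)-d(a)\bfe$.

\begin{lem}\label{lem:bijection}
There is a bijection~$\Psi:\calS\to\calX_L$ with the following properties, for all~$S$ and all addable~$a$.
\begin{itemize}
\item[(a)] The vertices of~$T_S(a)$ are full and closed in~$\Psi(S)$.
\item[(b)] If~$a$ is a switch,~$\Psi(S+a)$ is obtained from~$\Psi(S)$ by opening the vertex~$T_S(a)$. If~$a$ is a contour, it is obtained by translating by~$-\bfe$ the contents of those components of~$T_S(a)^c$ that come from odd holes, and then inserting the tiles of~$a$, translated by~$-d(a)\bfe$.
\item[(c)] Addable atoms whose positions are at distance at least~$2$ are compatible. At most~$C_0^m$ addable atoms of size~$m$ have a given vertex in their position, where~$C_0$ is an absolute constant.
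\end{itemize}
\end{lem}

Next we read each atom as a hyperedge on the set of even faces with a corner in~$B$. The \emph{terminals} of~$a$ are the even faces with a corner in~$T(a)$ and a corner outside~$T(a)$. There are at most~$2|a|$ of them. A switch \emph{joins} its two terminals. For a contour~$\gamma$, each terminal touches exactly one set~$\hat H$, and the translation from~$\hat H$ to~$H$ sends it to a~$+$ face of~$\sigma_\gamma$. The contour \emph{joins} two terminals if these faces lie in the same cluster of~$\sigma_\gamma$. The atoms of~$S$ thus generate an equivalence relation. We call its classes the \emph{classes of~$S$}, and write~$\kappa(S)$ for their number.

\begin{lem}\label{lem:weights}
We have~$\bbP(S)\propto q^{\kappa(S)}\prod_{a\in S}\zeta_a$, where~$\zeta_a=n$ for switches and~$0<\zeta_a\le(\eps^{1/9}/q)^{|a|}$ for contours.
\end{lem}

\begin{lem}\label{lem:planar}
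Fix~$S$ and three of its classes. Among the addable atoms with a terminal in each of these classes, no three have positions at mutual distance at least~$2$.
\end{lem}

We first deduce the main theorem, and prove the three lemmas afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:square}]
We show that the encoding is good, with~$\eta=1$ and~$\delta=1/2$, when~$\eps$ is small enough in terms of~$n$. Proposition~\ref{prop:main} then concludes. In this proof~$C$ denotes absolute constants. Fix~$S\in\calS$.

\smallskip\noindent\emph{Property (H2).} Adding~$a$ decreases~$\kappa$ by at most~$2|a|$, and by at most~$1$ if~$a$ is a switch. By Lemma~\ref{lem:weights},~$r_a\le1/n$ for switches and~$\sqrt{r_a}\le\beta^{|a|}$ for contours, where~$\beta=\eps^{1/18}n^{-3}$. If~$\beta$ is below a small absolute constant, Lemma~\ref{lem:bijection}(c) gives, for every vertex~$z$,
\begin{equation}\label{eq:peierls}
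	\sum_{\text{contours }a:\ z\in T_S(a)}|a|^3\,h_a\le C\beta,
	\qquad\text{while}\qquad h_a\le\frac C{\sqrt n}\ \text{ for switches}.
\end{equation}
This implies~(H2).

\smallskip\noindent\emph{Property (H1).} Let~$\calP_a$ be the set of pairs of distinct classes of~$S$ that lie in one class of~$S+a$. In the vector space with basis the classes of~$S$, let~$U_a$ be the span of the differences~$A-A'$ with~$\{A,A'\}\in\calP_a$. Then~$\kappa(S+a)=\kappa(S)-\dim U_a$. If~$a$ and~$b$ are compatible, then also~$\kappa(S+a+b)=\kappa(S)-\dim(U_a+U_b)$, so that
\[
	\rho_{ab}=q^{\dim(U_a\cap U_b)} .
\]
Otherwise~$\rho_{ab}=0$. In all cases~$\rho_{ab}\le1$. Since~$|\calP_a|\le\binom{2|a|}2$, we get~$|R(a,b)|\le2|a||b|$.

Suppose that~$a$ and~$b$ are compatible, and that at most two classes contain terminals of both. A vector of~$U_a\cap U_b$ is supported on these classes, and its coordinates sum to zero. Hence~$\dim(U_a\cap U_b)=|\calP_a\cap\calP_b|\in\{0,1\}$, which gives~$R(a,b)=0$. This applies to any two distinct switches. For a switch~$a$ we also have~$R(a,a)\le-q<0$.

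Write~$a\sim b$ if at least one of the two atoms is a contour, and either their positions are within distance~$1$, or three classes contain terminals of both. By the above and Lemma~\ref{lem:bijection}(c), with~$\tilde g_a=e^{-|a|/2}g_a/\sqrt{r_a}$,
\begin{equation}\label{eq:schur}
	\sum_{a,b}R(a,b)\,g_ag_b\le2\sum_{a\sim b}h_ah_b\,|\tilde g_a\tilde g_b|\le2\max_a\Big(h_a\sum_{b\sim a}h_b\Big)\sum_a\tilde g_a^2 .
\end{equation}

We claim that, for any three classes, the sum of~$h_b$ over the addable contours with a terminal in each of them is at most~$C\beta$. Let~$b_1$ be such a contour of minimal size. At most~$9|b_1|$ vertices are within distance~$1$ of its position. Every contour~$b$ of the family satisfies~$h_b\le|b|h_b/|b_1|$. By~\eqref{eq:peierls}, those whose position contains one of these vertices therefore contribute at most~$C\beta$. Remove them, and repeat with a smallest remaining contour~$b_2$, if there is one. By Lemma~\ref{lem:planar} nothing is left afterwards, which proves the claim.

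An atom~$a$ has terminals in at most~$(2|a|)^3$ triples of classes. The claim and~\eqref{eq:peierls} show that~$\sum_{b\sim a}h_b$ is at most~$C\beta$ if~$a$ is a switch, and at most~$C|a|^3/\sqrt n$ if~$a$ is a contour. Using~\eqref{eq:peierls} again, the maximum in~\eqref{eq:schur} is at most~$C\beta/\sqrt n$. This is below~$1/4$ for small~$\eps$,\footnote{It suffices that~$\eps\le c\,n^{63}$ for an absolute constant~$c>0$. We have not tried to optimise the exponent.} and~(H1) follows from~\eqref{eq:R}.

\smallskip\noindent\emph{Property (H3).} Let~$f$ have range~$k$, and set~$\sigma=\Psi(S)$ and~$\sigma'=\Psi(S+a)$. Let~$N$ be the set of vertices within distance~$k+1$ of~$T_S(a)$. For~$z\notin N$, the tiles on which~$f\circ\tau_z$ depends lie in one component of~$T_S(a)^c$. By Lemma~\ref{lem:bijection}(b), we have~$f(\tau_{z'}\sigma')=f(\tau_z\sigma)$, where~$z'=z-\bfe$ if this component is translated and~$z'=z$ otherwise.

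The map~$z\mapsto z'$ is injective, and is the identity outside a finite set. The complement~$N'$ of its image therefore has~$|N|$ elements, all within distance~$k+2$ of~$T_S(a)$. Thus
\[
	\nabla_aF(S)=\sum_{z\in N'}f(\tau_z\sigma')-\sum_{z\in N}f(\tau_z\sigma),
\]
and~$|\nabla_aF|\le2|N|\le Ck^2|a|$. This expression depends only on~$a$ and on the restriction of~$\sigma$ to the~$(2k+4)$-neighbourhood of~$T_S(a)$, up to translation. That neighbourhood is connected. If it is disjoint from~$T_S(b)$, then adding~$b$ moves it rigidly, together with the position of~$a$. Hence~$\nabla_aF(S+b)=\nabla_aF(S)$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bijection}]
We construct a bijection~$\calS(B)\to\calX(B)$ for all~$B$, by induction on~$|B|$. The \emph{hull} of a contour is the complement of its exterior. The vertices of the hull adjacent to the exterior belong to both the support and the footprint. For mutually exterior contours, non-adjacency of the supports, of the footprints and of the hulls are therefore equivalent. The same holds for the condition of lying in~$B$ without being adjacent to~$B^c$.

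In a configuration of~$\calX(B)$, the vertices outside all hulls are full. They form a~$*$-connected set, since paths can be rerouted around the outermost hulls. So their phase is even, and the outermost contours are standard. The configuration is thus specified by the following free choices:
\begin{itemize}
\item a family of standard contours whose hulls lie in~$B$, are disjoint, and are adjacent neither to each other nor to~$B^c$;
\item the set of open vertices among the vertices of~$B$ outside these hulls;
\item for each hole~$H$ of these contours, an element of~$\calX(\hat H)$, translated from~$\hat H$ to~$H$.
\end{itemize}
An element of~$\calS(B)$ is specified by the same choices, with switches in place of open vertices and~$\calS(\hat H)$ in place of~$\calX(\hat H)$. As~$|\hat H|<|B|$, this completes the induction.

Unwinding the induction gives the following description of~$\Psi(S)$. The tiles of each contour~$\gamma\in S$ are translated by~$-d(\gamma)\bfe$. For each vertex~$v\in B$ outside the footprints of these contours, the tile of~$\sigma^\circ$ at~$v$ is moved to~$v-d(v)\bfe$, and is opened if and only if~$v\in S$. Statements~(a) and~(b) follow, since~$d(v)=d(a)$ for all~$v\in T(a)$ when~$a$ is addable.

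If two addable atoms have intersecting or adjacent footprints, then they have the same value of~$d$, so their positions are within distance~$1$. This is the first part of~(c). For the second, the map~$v\mapsto v-d(v)\bfe$ is injective, so it is enough to count the atoms of size~$m$ with a given vertex in their footprint. The support of such a contour is a connected set of~$m$ vertices within distance~$m$ of that vertex, and each of its vertices carries one of~$18$ tiles.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Consider the~$+$ clusters of~$\Psi(S)$ that contain a face with a corner in~$B$, and let~$k_+$ be their number. They are bounded, and their boundaries are the~$\ell$ loops visiting~$B$. Orient these loops with~$+$ on the left, and let~$\chi$ be their total turning divided by~$2\pi$. Outer boundaries contribute~$1$ to~$\chi$ and inner boundaries contribute~$-1$, so
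\[
	\ell=2k_+-\chi .
\]
Up to an additive constant,~$\chi=\sum_{v\in B}\chi_v$, where~$\chi_v\le1/2$ depends only on the tile at~$v$. It equals~$1/2$ for a closed vertex and~$-1/2$ for an open one.

By the construction of~$\Psi$, the even faces that do not have all four corners in the footprint of one contour of~$S$ correspond bijectively to the~$+$ faces of~$\Psi(S)$ that do not have all four corners in one support. Connections between~$+$ faces occur only at open vertices and within supports, and these are exactly the connections recorded by the atoms. Hence two of these even faces are in the same class of~$S$ if and only if the corresponding faces are in the same cluster of~$\Psi(S)$. It follows that
\[
	k_+=\kappa(S)+\sum_{\text{contours }\gamma\in S}(c_\gamma-i_\gamma).
\]
Here~$c_\gamma\ge0$ counts the~$+$ clusters of~$\sigma_\gamma$ all of whose faces have four corners in the support, and~$i_\gamma\le|\gamma|$ counts the even faces with four corners in~$T(\gamma)$.

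We obtain the announced product form, with~$\zeta_a=n$ for switches and, for a contour~$\gamma$ with support~$K$,
\[
	\zeta_\gamma=q^{c_\gamma-i_\gamma}\prod_{v\in K}n^{1/2-\chi_v}\,\frac{\mathrm{wt}_v}{\sw}.
\]
All factors in the product are at most~$1$, and those of defects are at most~$\eps$. Since~$K$ contains at least~$|\gamma|/9$ defects, the bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:planar}]
Let~$G$ be the graph on the faces of~$\bbZ^2$ in which two faces are linked if they share an edge, or if they communicate through a full vertex of~$\Psi(S)$. At most one diagonal is present at each vertex, so~$G$ is planar. As shown in the previous proof, three classes containing terminals of addable atoms correspond to three distinct~$+$ clusters of~$\Psi(S)$. These are disjoint connected sets of~$G$.

For an addable atom~$a$, let~$X_a$ be the set of~$-$ faces of~$\Psi(S)$ with a corner in~$T_S(a)$. The vertices of~$T_S(a)$ are closed, and two adjacent ones share a~$-$ face. Since~$T_S(a)$ is connected,~$X_a$ is connected in~$G$. It is linked to every~$+$ face with a corner in~$T_S(a)$, and so to the cluster of every terminal of~$a$. Atoms whose positions are at distance at least~$2$ have disjoint sets~$X_a$. Three atoms as in the statement would therefore produce a~$K_{3,3}$ minor of~$G$.
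\end{proof}

\section{Open questions / perspectives}\label{sec:open}

Our argument restores the symmetry between the two colours. For positively associated models, the next step would be a non-coexistence theorem for infinite clusters. Without positive association, the general result of~\cite{KK26} applies only in the half-plane.

\begin{question}
In the regimes of Theorems~\ref{thm:square} and~\ref{thm:hex}, exclude the bi-infinite path, and prove Russo--Seymour--Welsh estimates.
\end{question}

On~$\bbH$, the value~$4/5$ comes from the faces that have a twin. Such faces should be rare, but~\eqref{eq:criterion} is required in every configuration. The proof of Proposition~\ref{prop:bochner} discards the term~$\rho_{ab}\psi_{ab}^2$, which penalises gradients concentrated on rare local patterns. Keeping this term is a natural way to approach the following.

\begin{question}
Prove that, for every~$n\in(0,1)$, the loop~$O(n)$ model on~$\bbH$ exhibits large loops for an interval of values of~$x$.
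\end{question}

Finally, Theorem~\ref{thm:square} is expected to hold for all~$n\le2$. For~$n>1$ the sum of squares dropped in~\eqref{eq:R} has the wrong sign, so a different mechanism is needed.

\begin{question}
Prove Theorem~\ref{thm:square} for~$n\in(1,2]$.
\end{question}

\end{document}
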